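\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
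\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Vol}{Vol}

\title{Surface group representations, Higgs bundles, and Witten's formula for real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
We compute the symplectic volume, weighted by the $L^2$ norm of the Higgs field, of the moduli space of representations of a closed surface group in any connected real semisimple Lie group with finite centre. The formula holds in every genus $g\geq 2$ and for every topological type, whether or not the moduli space is smooth. For compact groups it is Witten's formula. We deduce it from a Verlinde formula for real reductive groups, whose proof rests on the Milnor--Wood inequality for $\U(p,q)$-Higgs bundles.

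The terms of the formula are indexed by solutions of Bethe equations. We show that, as the weight is removed, these solutions converge to Vogan's parameters for tempered representations, and that the formal degrees of the discrete series take the place of the dimensions in Witten's formula. As applications, the trivial topological type always has the largest weighted volume, and the Toledo invariant of a random representation has order at most $\sqrt g$.

\tableofcontents

\section{Introduction}

Let $X$ be a closed Riemann surface of genus $g\geq 2$ and let $G$ be a connected real reductive Lie group. The moduli space of representations of $\pi_1X$ in $G$ is divided into subspaces $\cM(d)$ by a topological invariant $d\in\pi_1G$. The first questions about these subspaces are whether they are empty and whether they are connected. For $G=\U(p,q)$ and $\PU(p,q)$, Bradlow, Garc\'{\i}a-Prada and Gothen \cite{BGG} studied these questions through the minima of Hitchin's function $f$, the square of the $L^2$ norm of the Higgs field. Their work was completed in \cite{BGGH}, and there is now a large literature on other groups (see \cite{BCGGO}).

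For compact $G$ the theory goes much further. The Verlinde formula gives the dimensions of the spaces of generalized theta functions, and Witten's formula \cite{W} expresses the symplectic volume of $\cM(d)$ as a sum over the irreducible representations of the universal cover of $G$. The purpose of this paper is to obtain both formulas for non-compact real groups. The volume is then infinite, and the natural quantity to compute is
\[
 Z_d(u)=\int_{\cM(d)}e^{-uf}\,\frac{\omega^n}{n!},\qquad u>0,
\]
where $\omega$ is Goldman's symplectic form \cite{G}. This Laplace transform determines the volume of every sublevel set of $f$. By localization it involves all the critical submanifolds of $f$, which are moduli spaces of triples, chains and their analogues for other groups. Our method does not require a description of any of them.

The closest earlier work concerns complex groups. Moore, Nekrasov and Shatashvili \cite{MNS} predicted that in this case $Z_d(u)$ is a sum over solutions of Bethe equations. The corresponding equivariant Verlinde formula was proposed by Gukov and Pei \cite{GP} and proved by Andersen, Gukov and Pei \cite{AGP} and by Halpern-Leistner \cite{HL1}. Hausel, Mellit and Pei \cite{HMP} studied $\SL(2,\R)$, and Halpern-Leistner and Fernandez Herrero \cite{HLH} developed stratifications and index formulas for general gauged maps. We follow the strategy of \cite{AGP,HL1}: compute on the stack of all Higgs bundles by the index formula of Teleman and Woodward \cite{TW}, and then discard the unstable ones.

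For a real group there is an obstacle to the second step. The normal complex of an unstable stratum can have negative rank, and this rank depends on the Toledo invariants of the graded pieces of the adjoint bundle. These pieces are $\U(p,q)$-Higgs bundles, and the Milnor--Wood inequality of \cite{BGG} provides the estimate that is needed. The resulting condition on the level also makes the Bethe equations the critical point equations of a convex function. This allows us to solve them for all values of the equivariant parameter, and so to pass to the limit which gives the volume. The use of convexity for Bethe equations goes back to Yang and Yang \cite{YY}, and for root systems to Heckman and Opdam \cite{HO}.

We now summarize the contents and the main results. Section \ref{sec:higgs} fixes notation. Let $\fg^\C=\fh\oplus\fm$ be the complexified Cartan decomposition, let $\Delta$ be the set of roots of $\fh$, and let $\Pi$ be the multiset of weights of $\fm$. Let $\rho$ be half the sum of the positive roots of $\fh$, and let $\kappa$ be the invariant form used to define $\omega$. We write $P^+$ for the set of highest weights of the universal cover of a maximal compact subgroup of $G$. It carries a natural measure, which is a multiple of counting measure when $\pi_1G$ is finite.

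In Section \ref{sec:unstable} we show that the unstable strata do not contribute. In Section \ref{sec:verlinde} we prove the Verlinde formula for real groups (Theorem \ref{thm:verlinde}). In Section \ref{sec:volume} we deduce our main result.

\begin{theorem*}[Theorem \ref{thm:witten}]
Let $G$ be a connected real semisimple Lie group with finite centre $Z$. For $\mu\in P^+$ and $u>0$ the equation
\[
 \kappa x+\sum_{\beta\in\Pi}\arctan\Bigl(\frac{\beta(x)}{u}\Bigr)\beta=2\pi(\mu+\rho)
\]
has a unique real solution $x=x_\mu(u)$. For every $g\geq2$ and $d\in\pi_1G$,
\[
 Z_d(u)=|Z|\int_{P^+}e^{-2\pi i\mu(d)}\,a_u\bigl(x_\mu(u)\bigr)^{g-1}\,d\mu ,
\]
where
\begin{equation}\label{eq:a}
 a_u(x)=\frac{\det\Bigl(\kappa+\sum_{\beta\in\Pi}\dfrac{u\,\beta\otimes\beta}{u^2+\beta(x)^2}\Bigr)}
 {\prod_{\alpha\in\Delta}|\alpha(x)|\ \prod_{\beta\in\Pi}\bigl(u^2+\beta(x)^2\bigr)^{1/2}} .
\end{equation}
\end{theorem*}

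In this form the formula involves only representations of the maximal compact subgroup. In Section \ref{sec:tempered} we find that it is also related to the infinite dimensional representations of $G$.

\begin{theorem*}[Theorem \ref{thm:vogan}]
As $u\to0$, the linear form $\kappa x_\mu(u)/2\pi$ converges to Vogan's parameter $\lambda_a(\mu)$. If $\mu$ is the highest weight of the lowest compact type of a discrete series representation $\pi$, then $a_u(x_\mu(u))$ converges to $C\deg(\pi)^{-2}$, where $\deg$ is the formal degree and $C$ is independent of $\pi$.
\end{theorem*}

In Section \ref{sec:applications} we use the positivity of $a_u$ to compare the topological types.

\begin{theorem*}[Corollaries \ref{cor:largest} and \ref{cor:toledo}]
We have $Z_d(u)<Z_0(u)$ for all $d\neq0$. Suppose that $G$ is simple and of Hermitian type. Fix $u$, and choose a representation at random for the measure $e^{-uf}\omega^n$. If $\tau$ is its Toledo invariant, then as $g\to\infty$ the law of $\tau/\sqrt g$ converges to an average of finitely many centred, possibly degenerate, Gaussian laws.
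\end{theorem*}

We end by writing out the formulas for $\U(p,q)$ and $\SL(2,\R)$.

Three limitations should be noted. The formulas do not separate connected components with the same topological invariant. They do not give Betti numbers. Finally, the Verlinde formula computes an Euler characteristic, which we identify with a dimension of sections only at large level and when all semistable Higgs bundles are unobstructed. The volume formula needs no such hypothesis.

\section{Representations of surface groups and Higgs bundles}\label{sec:higgs}

\subsection{Definitions}

Let $G$ be a connected real reductive Lie group with compact centre $Z$. We fix a finite dimensional complex representation $R$ of $G$ with finite kernel. Let $H$ be the complexification of a maximal compact subgroup, so that $\fg^\C=\fh\oplus\fm$.

Let $T\subset H$ be a maximal torus with cocharacter lattice $\Lambda$ and Weyl group $W$, and put $\fa=\Lambda\otimes\R$. An element $\xi\in\fa$ defines $e^{i\xi}\in T$, which is trivial exactly when $\xi\in2\pi\Lambda$. The multiset $\Pi$ of weights of $\fm$ includes the zero weights, and $\Pi=-\Pi$. Define
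\[
 \k\kappa=\sum_{\varepsilon\text{ weight of }R}\varepsilon\otimes\varepsilon,\qquad
 c_\fh=\frac12\sum_{\alpha\in\Delta}\alpha\otimes\alpha,\qquad
 c_\fm=\frac12\sum_{\beta\in\Pi}\beta\otimes\beta .
\]
These are integral $W$-invariant forms on $\Lambda$, and $\kappa$ is positive definite. We also view them as maps $\fa\to\fa^*$. Determinants of forms are taken in a basis of $\Lambda$.

Let $P\subset\fa^*$ be the group of linear forms which are integral on the coroots, and let $P^+$ be its dominant part. The quotient $P/\Lambda^*$ is the Pontryagin dual of $\pi_1G=\pi_1H$. We give $P$ the Haar measure for which this quotient has mass one.

Let $\fz\subset\fa$ be the common kernel of $\Delta\cup\Pi$, which corresponds to $Z$. We represent $d\in\pi_1G$ by an element of $\Lambda$ and denote its orthogonal projection to $\fz$ by $d_0$. Thus $d_0=0$ when $G$ is semisimple.

\subsection{Moduli spaces}

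Let $K$ be the canonical bundle of $X$. A \emph{$G$-Higgs bundle} is a pair $(E,\Phi)$, where $E$ is a holomorphic principal $H$-bundle and $\Phi\in H^0(E(\fm)\otimes K)$. It is semistable if and only if the adjoint Higgs bundle $(E(\fg^\C),\ad\Phi)$ is. Its deformations are governed by the complex
\[
 C^\bullet\colon E(\fh)\xrightarrow{\ \ad\Phi\ }E(\fm)\otimes K .
\]
We recall the following facts from \cite{Hi,S,GGM}.

The polystable $G$-Higgs bundles of type $d$ are those which admit a solution of Hitchin's equations. Their moduli space $\cM(d)$ is projective over the Hitchin base, on which $\C^*$ acts with positive weights by scaling $\Phi$. It is homeomorphic to the moduli space of reductive representations of type $d$ of $\pi_1X$, or of its universal central extension if $d_0\neq0$. The function
\[
 f(E,\Phi)=\frac1{2\pi}\int_X i\,\tr_R(\Phi\wedge\Phi^*)
\]
is continuous and proper. At a polystable point, $\HH^0(C^\bullet)\oplus\HH^2(C^\bullet)^*$ is the complexified Lie algebra of the centralizer of the representation.

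Let $\cM^\circ(d)$ be the $\C^*$-invariant Zariski open subset where the centralizer is $Z$. There $\HH^2(C^\bullet)=0$, and $\cM^\circ(d)$ is smooth of dimension
\[
 n=(g-1)\dim G+\dim Z .
\]
It may be empty, as for the maximal components of $\U(p,q)$ with $p\neq q$.

\begin{lemma}\label{lem:small}
The complement of $\cM^\circ(d)$ has dimension less than $n$.
\end{lemma}

\begin{proof}
Stratify the complement by the conjugacy class of the centralizer. The subalgebra $\fl\subset\fg$ fixed by the centralizer is reductive and proper. The tangent space of the stratum is contained in $H^1(X,\fl)$, so the stratum has complex dimension at most $(g-1)\dim\fl+\dim\fz(\fl)$. The centralizer of $\fz(\fl)$ contains $\fl$, and its complexification is a Levi subalgebra of codimension at least $2(\dim\fz(\fl)-\dim Z)$. The assertion follows.
\end{proof}

\subsection{The determinant bundle}

Fix a square root of $K$ and a point $x_0\in X$. A representation $V$ of $H$ defines on the stack $\Bun_H$ a complex and a vector bundle,
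\[
 E_XV=R\Gamma(X,E(V)\otimes K^{1/2}),\qquad E_{x_0}V=E(V)_{x_0}.
\]
Put $\cD=(\det E_XR)^{-1}$. If $k$ is a positive integer such that $\nu=k\kappa d_0$ lies in $\Lambda^*$, then $\nu$ is a character of $H$, and we set
\[
 \cL_k=\cD^k\otimes E_{x_0}\nu .
\]
For sufficiently divisible $k$ this line bundle descends to an ample line bundle on $\cM(d)$. Indeed, it is the pull-back of the determinant bundles of \cite{S} under the finite map defined by the irreducible summands of $R$.

\begin{definition}
Suppose that $G$ is semisimple. Let $\omega$ be the $L^2$ K\"ahler form on $\cM^\circ(d)$, that is, Goldman's form for the trace form of $R$, scaled to represent $c_1(\cD)$. We put
\[
 Z_d(u)=\int_{\cM^\circ(d)}e^{-uf}\,\frac{\omega^n}{n!}.
\]
\end{definition}

Let $\fM(d)$ be the derived stack of all $G$-Higgs bundles of type $d$. It is the total space of $R\Gamma(X,E(\fm)\otimes K)$ over $\Bun_H^d$. It is quasi-smooth, with tangent complex $R\Gamma(C^\bullet)[1]$. The open substack $\fM^{ss}(d)$ of semistable points has good moduli space $\cM(d)$. We grade cohomology by the degree in $\Phi$.

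\begin{definition}
The \emph{Verlinde series} of $G$ is
\[
 \chi_t(d,k)=\sum_{i,j}(-1)^i\,t^j\dim H^i\bigl(\fM^{ss}(d),\cL_k\bigr)_j .
\]
\end{definition}

Let $\cF_i$ be the direct image on $\cM(d)$ of the $i$-th homotopy sheaf of the structure sheaf of $\fM^{ss}(d)$. Then $\cF_0=\mathcal O$. The other $\cF_i$ are coherent, finitely many are non-zero, and they are supported where $\HH^2(C^\bullet)\neq0$. For large and divisible $k$, Serre vanishing over the Hitchin base gives
\begin{equation}\label{eq:serre}
 \chi_t(d,k)=\sum_{i,j}(-1)^i\,t^j\dim H^0\bigl(\cM(d),\cF_i\otimes\cL_k\bigr)_j .
\end{equation}
For every $k$, the cohomology is a finitely generated graded module over the functions on the Hitchin base. Hence $\chi_t(d,k)$ converges for $0<|t|<1$.

\section{Unstable Higgs bundles}\label{sec:unstable}

\subsection{The Harder--Narasimhan stratification}

The Harder--Narasimhan filtration of the adjoint Higgs bundle is unique, so it is compatible with the splitting $E(\fh)\oplus E(\fm)$. It comes from a reduction of $E$ to the parabolic subgroup of $H$ defined by a rational cocharacter $\eta\in\fz^\perp$. These reductions define a $\C^*$-invariant $\Theta$-stratification of $\fM(d)$ (see \cite{HL1,HLH}).

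Write $\fh_j$ and $\fm_j$ for the eigenspaces of $\eta$ with eigenvalue $j\in\mathbb Q$. The centre of a stratum parametrizes the associated graded objects. At a point of the centre, $E$ is a bundle for the centralizer of $\eta$, the Higgs field takes values in $\fm_0$, and
\begin{equation}\label{eq:HN}
 \bigl(E(\fh_j)\oplus E(\fm_j),\ad\Phi\bigr)\quad\text{is semistable of slope }j .
\end{equation}
The virtual normal bundle of the stratum is
\[
 N=\bigoplus_{j<0}N_j,\qquad N_j=R\Gamma\bigl(E(\fh_j)\to E(\fm_j)\otimes K\bigr)[1].
\]

We use the following form of the quantization theorem. It is due to Teleman \cite{T} for smooth stacks and to Halpern-Leistner \cite{HL1,HL2} for quasi-smooth ones.

\begin{proposition}\label{prop:quant}
Let $\mathcal S$ be a closed $\Theta$-stratum in a quasi-smooth stack, with cocharacter $\eta$ and virtual normal bundle $N$ of negative weights. Let $\cL$ be a line bundle. If the weight of $\eta$ on $\cL\otimes\det N$ is negative along the centre of $\mathcal S$, then the cohomology of $\cL$ with supports in $\mathcal S$ vanishes.
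\end{proposition}

To fix the signs we recall the reason. Locally the stack is the derived zero locus of a section of a vector bundle on a smooth quotient stack. The Koszul complex shows that all the weights in the local cohomology of $\cL$ are at most the weight of $\cL\otimes\det N$. So there are no invariants.

\subsection{The Milnor--Wood estimate}

\begin{definition}
We call the level $k$ \emph{convex} if $k\kappa+c_\fh-c_\fm$ is positive definite.
\end{definition}

All large levels are convex. If $G$ is compact or complex, then every positive level is convex.

\begin{lemma}\label{lem:weight}
On the centre of a stratum, the weight of $\eta$ on $\cL_k\otimes\det N$ is at most $-(k\kappa+c_\fh-c_\fm)(\eta,\eta)$.
\end{lemma}

\begin{proof}
Let $p_j,q_j$ be the ranks and $a_j,b_j$ the degrees of $E(\fh_j)$ and $E(\fm_j)$. By \eqref{eq:HN} these two bundles form a semistable $\U(p_j,q_j)$-Higgs bundle with $a_j+b_j=j(p_j+q_j)$. Let $\tau_j=2(q_ja_j-p_jb_j)/(p_j+q_j)$ be its Toledo invariant. Then
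\[
 b_j-a_j=j(q_j-p_j)-\tau_j .
\]
The Milnor--Wood inequality \cite[Section 3.4]{BGG} states that
\[
 |\tau_j|\leq2\min\{p_j,q_j\}(g-1),
\]
and this is at most $(p_j+q_j)(g-1)$. By Riemann--Roch,
\[
 \rk N_j=(p_j+q_j)(g-1)+b_j-a_j\geq j(q_j-p_j).
\]
The weight on $\det N$ is therefore
\[
 \sum_{j<0}j\rk N_j\leq\sum_{j<0}j^2(q_j-p_j)=(c_\fm-c_\fh)(\eta,\eta).
\]

Let $e\in\Lambda$ represent the topological type of $E$ as a bundle for the centralizer of $\eta$. Since $\nu(\eta)=0$, the weight on $\cL_k$ is $-k\kappa(e,\eta)$. It remains to see that $\kappa(e,\eta)=\kappa(\eta,\eta)$.

The adjoint Higgs bundle splits according to the simple factors of $\fg$, and \eqref{eq:HN} holds for each summand. On each factor $\kappa$ is a multiple of the Killing form. For the Killing form the identity reads
\[
 \sum_j j\,(a_j+b_j)=\sum_j j^2(p_j+q_j),
\]
which follows from \eqref{eq:HN}.
\end{proof}

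\begin{corollary}\label{cor:stack}
If $k$ is convex, then
\[
 \chi_t(d,k)=\chi\bigl(\Bun_H^d,\ \cL_k\otimes\lambda_{-t}R\Gamma(X,E(\fm))\bigr),
\]
where $\lambda_{-t}=\sum_j(-t)^j\Lambda^j$.
\end{corollary}

\begin{proof}
On an unstable stratum $\eta\neq0$. By Lemma \ref{lem:weight} and Proposition \ref{prop:quant}, adding the strata one at a time does not change the cohomology of $\cL_k$. Passing to the limit in each degree in $\Phi$, we may replace $\fM^{ss}(d)$ by $\fM(d)$.

Since $\fm$ is self-dual, Serre duality identifies the dual of $R\Gamma(E(\fm)\otimes K)$ with $R\Gamma(E(\fm))[1]$. So the direct image on $\Bun^d_H$ of the structure sheaf of $\fM(d)$ is $\Sym(R\Gamma(E(\fm))[1])$.
\end{proof}

\section{The Verlinde formula}\label{sec:verlinde}

\subsection{The Bethe equations}

Fix a convex level $k$ and put $\kappa'=k\kappa+c_\fh$. For $0\leq t<1$ consider the function
\[
 S_t(\xi)=\frac12\kappa'(\xi,\xi)-\sum_{\beta\in\Pi}\Li_2\bigl(te^{i\beta(\xi)}\bigr),\qquad\xi\in\fa .
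\]
It is real because $\Pi=-\Pi$. Its first two derivatives are
\begin{align}
 \nabla S_t&=\kappa'\xi-\sum_{\beta\in\Pi}\arg\bigl(1-te^{i\beta(\xi)}\bigr)\,\beta,\label{eq:grad}\\
 \nabla^2S_t&=k\kappa+c_\fh-c_\fm+\frac12\sum_{\beta\in\Pi}\frac{1-t^2}{|1-te^{i\beta(\xi)}|^2}\,\beta\otimes\beta .\label{eq:hess}
\end{align}
The \emph{walls} in $\fa$ are the hyperplanes $\alpha(\xi)=2\pi m$, with $\alpha\in\Delta$ and $m\in\Z$. Let $P^{reg}$ be the set of $\lambda\in P$ such that $2\pi\kappa'^{-1}\lambda$ lies on no wall.

\begin{lemma}\label{lem:bethe}
For every $\lambda\in\fa^*$ the equation $\nabla S_t(\xi)=2\pi\lambda$ has a unique solution $\xi_\lambda\in\fa$. It is analytic in $\lambda$ and $t$. It lies on a given wall for one value of $t$ if and only if it does so for all values.
\end{lemma}

\begin{proof}
By \eqref{eq:hess} the Hessian is bounded below by a positive definite form. Hence $\nabla S_t$ is an analytic diffeomorphism from $\fa$ to $\fa^*$.

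It is equivariant for $W\ltimes2\pi\Lambda$, where translations act on $\fa^*$ through $\kappa'$. Each wall is the fixed set of a reflection in this group. So its image is the fixed set of the same reflection on $\fa^*$, which does not depend on $t$.
\end{proof}

Off the walls we define the positive function
\[
 A_t(\xi)=\frac{\det\nabla^2S_t(\xi)}{\prod_{\alpha\in\Delta}\bigl(1-e^{i\alpha(\xi)}\bigr)\prod_{\beta\in\Pi}\bigl(1-te^{i\beta(\xi)}\bigr)} .
\]

\subsection{The index}

We state the theorem of Teleman and Woodward in our conventions.

\begin{theorem}[\cite{TW}]\label{thm:TW}
Suppose that $\pi_1H$ is torsion free. Let $U$ and $V$ be power series in $t$ with coefficients in the complexified representation ring of $H$, where $V$ has no constant term. Put $S(\xi)=\frac12\kappa'(\xi,\xi)+\tr_V(e^{i\xi})$, and let $\xi_\lambda$ be the formal solution of $\nabla S(\xi)=2\pi\lambda$. Then
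\[
 \sum_d\chi\bigl(\Bun_H^d,\cD^k\otimes\exp(E_XV)\otimes E_{x_0}U\bigr)
 =\frac1{|W|}\sum_\lambda\tr_U(e^{i\xi_\lambda})
 \left(\frac{\det\nabla^2S(\xi_\lambda)}{\prod_{\alpha\in\Delta}(1-e^{i\alpha(\xi_\lambda)})}\right)^{g-1},
\]
where $\lambda$ runs over $P^{reg}\cap(\rho+\Lambda^*)$ modulo $\kappa'\Lambda$. The sum on the left is finite in each degree in $t$.
\end{theorem}

\begin{theorem}\label{thm:verlinde}
Suppose that $\pi_1G$ is torsion free. Let $k$ be a convex level with $k\kappa d_0\in\Lambda^*$. Then for $0\leq t<1$,
\begin{equation}\label{eq:verlinde}
 \chi_t(d,k)=\frac1{|W|}\int_{P^{reg}/\kappa'\Lambda}e^{-2\pi i(\lambda-\rho)(d-d_0)}\,A_t(\xi_\lambda)^{g-1}\,d\lambda .
\end{equation}
If $\HH^2(C^\bullet)=0$ at all semistable points and $k$ is large and divisible, this is the graded dimension of $H^0(\cM(d),\cL_k)$.
\end{theorem}

\begin{proof}
We compute the right hand side of Corollary \ref{cor:stack}. In rational K-theory,
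\[
 R\Gamma(E(\fm))=E_X\fm+(1-g)E_{x_0}\fm .
\]
The Adams operations satisfy $\psi^rE_X\fm=\frac1rE_X\psi^r\fm$, by Riemann--Roch (cf.\ \cite[Section 6]{TW}). Since $\lambda_{-t}=\exp(-\sum_r t^r\psi^r/r)$, we can apply Theorem \ref{thm:TW} with
\[
 V=-\sum_{r\geq1}\frac{t^r}{r^2}\,\psi^r\fm,\qquad U=\nu\otimes(\lambda_{-t}\fm)^{1-g}.
\]
Then $S=S_t$. Keep $\nu$ fixed, and let $I_e$ be the index on the component $e\in\pi_1H$. The theorem gives $\sum_eI_e$, and we must extract $I_d=\chi_t(d,k)$.

Let $\zeta\in\fa^W$, so that $e^{i\zeta}$ is central in $H$. Decompose $\fm$ under the connected centre of $H$, and replace $t$ by $te^{i\beta(\zeta)}$ on the summand containing the weight $\beta$. The connected centre acts on $\cD^k$ over $\Bun_H^e$ with weight $-k\kappa e$, and only terms of total central weight zero contribute to an index. So the substitution multiplies $I_e$ by $e^{i(k\kappa e-\nu)(\zeta)}$.

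On the right hand side of Theorem \ref{thm:TW}, take $\xi+\zeta$ as the new variable and put $2\pi\vartheta=k\kappa\zeta$. The factor $e^{-i\nu(\zeta)}$ cancels, and we obtain
\[
 \sum_ee^{2\pi i\vartheta(e)}I_e=\frac1{|W|}\sum_\lambda e^{i\nu(\xi_\lambda)}A_t(\xi_\lambda)^{g-1},
\]
where now $\lambda$ runs over $P^{reg}\cap(\rho+\vartheta+\Lambda^*)$ modulo $\kappa'\Lambda$.

Evaluating \eqref{eq:grad} on $d_0$ gives $\nu(\xi_\lambda)=2\pi\lambda(d_0)$, and $\rho(d_0)=0$. Since $\pi_1H$ is torsion free, every class in $P/\Lambda^*$ is represented by some $\vartheta$. Fourier inversion on $P/\Lambda^*$ proves \eqref{eq:verlinde} as an identity of power series.

Both sides are analytic on $[0,1)$, the right hand side by Lemma \ref{lem:bethe} and compactness of the domain of integration. Hence they agree there. The last assertion follows from \eqref{eq:serre}.
\end{proof}

\section{Volumes}\label{sec:volume}

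In this section $G$ is semisimple with finite centre, so $n=(g-1)\dim G$. We make no assumption on $\pi_1G$. Limits in $k$ are taken along sufficiently divisible integers.

\subsection{From sections to volumes}

Let $M$ be a $\C^*$-variety of dimension at most $n$, projective over an affine space with positive weights. Let $L$ be an ample equivariant line bundle on it, and put
\[
 \Vol_u(M,L)=\lim_{k\to\infty}k^{-n}\sum_je^{-uj/k}\dim H^0(M,L^k)_j .
\]
We recall the standard properties of this limit. An equivariant embedding of $M$ in the product of a projective space and the affine space gives a smooth invariant metric on $L$, with curvature form $\omega_0$ and proper moment map $f_0$. The fixed point formulas in K-theory and in cohomology, applied to an equivariant resolution, show that the limit exists and that
\begin{equation}\label{eq:algvol}
 \Vol_u(M,L)=\int_Me^{-uf_0}\,\frac{\omega_0^n}{n!}.
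\end{equation}
Tensoring $L^k$ with a coherent equivariant sheaf multiplies the contribution of each $n$-dimensional component by the generic rank of the sheaf there. In particular, sheaves with support of smaller dimension contribute zero, and pull-back by a finite map multiplies the volume by the degree.

\begin{proposition}\label{prop:analytic}
We have $Z_d(u)=\Vol_u(\cM(d),\cD)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:small} it is enough to consider the closure $M$ of a connected component of $\cM^\circ(d)$.

On the affine space of all pairs $(\bar\partial_E,\Phi)$, give $\cD$ the Quillen metric \cite{Q}, with its square norm multiplied by $e^{-f}$. This metric is invariant under unitary gauge transformations and under the circle. Its curvature is the flat $L^2$ K\"ahler form, and the moment map equation of the gauge group is Hitchin's equation.

Restrict the metric to the solutions of Hitchin's equations and pass to the quotient. We obtain a continuous invariant metric on the $\mathbb Q$-line bundle $\cD$ over $M$. On $\cM^\circ(d)$ it is smooth, with curvature $\omega$ and moment map $f$.

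We compare it with the smooth metric, using the following fact from the theory of Bedford and Taylor \cite{BT}. Suppose that a line bundle on an irreducible projective variety of dimension $m$ has a continuous metric which is smooth and semipositive off a proper subvariety. Then the integral of the $m$-th power of the curvature over the complement of that subvariety is the degree of the line bundle. Indeed, on a resolution the local potentials are bounded, so they extend as plurisubharmonic functions, and their Monge--Amp\`ere measure does not charge subvarieties.

If $\C^*$ acts trivially on $M$, this proves the proposition. Suppose that it does not. Up to a constant factor, $f$ is the derivative of the logarithm of the norm along the orbits of $\R_{>0}$ in $\cD$. It is non-decreasing along the orbits in $M$. Both statements hold on $\cM^\circ(d)$, and therefore on $M$ by continuity. The same is true of $f_0$. In particular $f$ and $f_0$ agree at the fixed points, where both equal the weight of the action on $\cD$.

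Let $s$ be a rational number which is not one of these finitely many weights. Since $f$ and $f_0$ are proper, the compact sets $f^{-1}(s)$ and $f_0^{-1}(s)$ meet the same $\C^*$-orbits. These are the stable orbits for the linearization shifted by $s$. So both level sets map onto the same projective quotient $M_s$.

The two metrics, restricted to their level sets, descend to continuous metrics on the same $\mathbb Q$-line bundle over $M_s$. Off a proper subvariety they are smooth, and their curvatures are the two reduced symplectic forms. By the fact recalled above, the two reduced spaces have the same volume. The argument applies equally to real $s$, with an $\R$-line bundle.

The density of $f_*\omega^n$ at $s$ is this reduced volume, multiplied by a constant which depends only on $n$ and the generic stabilizer. The same holds for $(f_0)_*\omega_0^n$. The fixed locus has measure zero, so the two measures are equal. We conclude by \eqref{eq:algvol}.
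\end{proof}

The right hand side of \eqref{eq:verlinde} makes sense for every $G$. Denote its value at $t=e^{-u/k}$ by $I_k(d,u)$.

\begin{proposition}\label{prop:limit}
We have $Z_d(u)=\lim_kk^{-n}I_k(d,u)$.
\end{proposition}

\begin{proof}
Choose a finite cover $G_1\to G$ with $\pi_1G_1$ torsion free. Embed its kernel $F$ in a compact torus $C$ and put $\hat G=(G_1\times C)/F$. The maximal compact subgroups of $\hat G$ and $G_1$ have the same derived group, so $\pi_1\hat G$ is torsion free. Also $\hat G/C=G$. (For $G=\PU(p,q)$ one can take $\hat G=\U(p,q)$.)

We mark the objects belonging to $\hat G$ with a hat. Let $\hat R$ be the sum of $R$ and a faithful representation of $C/F$, and lift $d$ to $\hat d$. Let $\Lambda_C$ be the cocharacter lattice of $C$, let $r$ be its rank, and put $\delta=\det(\hat\kappa|_{\Lambda_C})$. Then $\hat n=n+rg$.

The space $\hat\cM(\hat d)$ has a finite map to the product of $\cM(d)$ and a component of the moduli space for $C/F$. The determinant bundle is pulled back from an exterior product. Over $\cM^\circ(d)$ the first projection is a principal bundle for the abelian variety $\Hom(\pi_1X,C)$, whose volume is $\delta^g$. By \eqref{eq:serre}, Lemma \ref{lem:small} and Proposition \ref{prop:analytic},
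\[
 \lim_kk^{-\hat n}\hat\chi_{e^{-u/k}}(\hat d,k)=\delta^g\,Z_d(u).
\]

Now apply Theorem \ref{thm:verlinde} to $\hat G$. The exact sequence $0\to\Lambda_C\to\hat\Lambda\to\Lambda\to0$ splits orthogonally over $\R$. Hence $\hat A_t=k^r\delta A_t$, and the integrand depends only on the component of $\lambda$ in $\fa^*$. The fibres of $\hat P/\hat\kappa'\hat\Lambda\to P/\kappa'\Lambda$ have mass $k^r\delta$. Therefore
\[
 \hat\chi_{e^{-u/k}}(\hat d,k)=(k^r\delta)^gI_k(d,u),
\]
and the proposition follows.
\end{proof}

\subsection{The limit of the Bethe equations}

For $u>0$ put
\[
 Y_u(x)=\frac12\kappa(x,x)+\sum_{\beta\in\Pi}\int_0^{\beta(x)}\arctan(s/u)\,ds .
\]
Its Hessian is the form in the numerator of \eqref{eq:a}, so $\nabla^2Y_u\geq\kappa$. Hence
\[
 \nabla Y_u(x)=2\pi(\mu+\rho)
\]
has a unique solution $x_\mu(u)$. Since $Y_u$ is $W$-invariant, this solution is strictly dominant for $\mu\in P^+$.

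\begin{theorem}\label{thm:witten}
Let $G$ be a connected real semisimple Lie group with finite centre $Z$. For all $g\geq2$, $d\in\pi_1G$ and $u>0$,
\begin{equation}\label{eq:witten}
 Z_d(u)=|Z|\int_{P^+}e^{-2\pi i\mu(d)}\,a_u\bigl(x_\mu(u)\bigr)^{g-1}\,d\mu ,
\end{equation}
and the integral converges absolutely.
\end{theorem}

\begin{proof}
We compute the limit in Proposition \ref{prop:limit}. Put $t=e^{-u/k}$ and $l=\dim\fa$, and write $\|s\|$ for the distance from $s$ to $2\pi\Z$. The positive constants $c$ and $C$ below do not depend on $k$.

\emph{A uniform bound.} For large $k$, formula \eqref{eq:hess} gives
\begin{equation}\label{eq:bilip}
 ck\kappa\leq\nabla^2S_t\leq Ck\kappa .
\end{equation}
By Lemma \ref{lem:bethe}, the wall $\alpha(\xi)=2\pi m$ corresponds to the hyperplane
\[
 \lambda(\alpha^\vee)=\tfrac m2\kappa'(\alpha^\vee,\alpha^\vee).
\]
A point of $P^{reg}$ is at distance at least $c$ from all these hyperplanes. So $\|\alpha(\xi_\lambda)\|\geq c/k$ by \eqref{eq:bilip}. Also $|1-te^{is}|\geq c(k^{-1}+\|s\|)$. Since $\dim G=l+|\Delta|+|\Pi|$, we get
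\begin{equation}\label{eq:bound}
 k^{-\dim G}A_t(\xi_\lambda)\leq C\prod_{\gamma\in\Delta\cup\Pi}\bigl(1+k\|\gamma(\xi_\lambda)\|\bigr)^{-1}.
\end{equation}

\emph{The tails.} By \eqref{eq:bilip}, the set of $\lambda\in P$ for which $\xi_\lambda$ lies in a given ball of radius $1/k$ has measure at most $C$. On such a ball the right hand side of \eqref{eq:bound} varies by a bounded factor.

Let $\gamma_1\in\Delta\cup\Pi$ be non-zero. As $G$ is semisimple, it extends to a basis $\gamma_1,\dots,\gamma_l$ of $\fa^*$ contained in $\Delta\cup\Pi$. Each $-\gamma_i$ also belongs to $\Delta\cup\Pi$, and $g-1\geq1$. So the part of $k^{-n}I_k$ where $k\|\gamma_1(\xi_\lambda)\|\geq L$ is bounded in absolute value by
\[
 Ck^l\int_{k\|\gamma_1(\xi)\|\geq L-C}\ \prod_{i=1}^l\bigl(1+k\|\gamma_i(\xi)\|\bigr)^{-2}\,d\xi ,
\]
the integral being over part of $\fa/2\pi\Lambda$. The $\gamma_i$ define a finite covering of $(\R/2\pi\Z)^l$, so this is $O(1/L)$, uniformly in $k$.

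\emph{The main term.} Let $\Lambda_Z\subset\fa$ be the lattice on which all elements of $\Delta\cup\Pi$ are integral, so that $\Lambda_Z/\Lambda\cong Z$. For fixed $L$ and large $k$, the remaining points $\xi_\lambda$ lie within $CL/k$ of $2\pi\Lambda_Z$.

We have $c_\fh\Lambda_Z\subset\Lambda^*$, and $k\kappa\Lambda_Z\subset\Lambda^*$ for divisible $k$. Hence the integrand is invariant under translation of $\lambda$ by $\kappa'\Lambda_Z$. So the $|Z|$ classes contribute equally, and we need only consider the origin.

Put $\xi=x/k$. By \eqref{eq:grad}, the maps $x\mapsto\nabla S_t(x/k)$ converge to $\nabla Y_u$, together with their derivatives, uniformly on compact sets. Therefore $k\xi_\lambda\to(\nabla Y_u)^{-1}(2\pi\lambda)$, and $k^{-\dim G}A_t(x/k)\to a_u(x)$ off the walls.

In a fixed bounded set and for large $k$, the elements of $P^{reg}$ are the $W$-translates of the points $\mu+\rho$ with $\mu\in P^+$. The integrand is $W$-invariant. Letting first $k$ and then $L$ tend to infinity proves \eqref{eq:witten}. Absolute convergence follows from the limit of \eqref{eq:bound}, namely
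\begin{equation}\label{eq:bound2}
 a_u(x_\mu)\leq C\prod_{\gamma\in\Delta\cup\Pi}\bigl(1+|\gamma(x_\mu)|\bigr)^{-1}.\qedhere
\end{equation}
\end{proof}

\begin{remark}
If $G$ is compact, then $\Pi$ is empty and $\kappa x_\mu=2\pi(\mu+\rho)$. By Weyl's formula, $a_u(x_\mu)$ is a constant multiple of $(\dim V_\mu)^{-2}$, and \eqref{eq:witten} is Witten's formula. For $\mathrm{SU}(2)$ it gives $2\zeta(2g-2)/(2\pi^2)^{g-1}$.
\end{remark}

\section{Tempered representations}\label{sec:tempered}

We continue to assume that $G$ is semisimple, and we use $\kappa$ to define an inner product on $\fa^*$. The non-zero elements of $\Delta\cup\Pi$ form a possibly non-reduced root system, whose Weyl group preserves their multiplicities.

Given $\mu\in P^+$, choose a closed chamber $\mathcal C$ of this root system which contains $\mu+2\rho$. Let $\rho_{\mathcal C}$ be half the sum, with multiplicities, of the roots which are positive on $\mathcal C$.

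\begin{definition}
\emph{Vogan's parameter} $\lambda_a(\mu)$ is the point of $\mathcal C$ nearest to $\mu+2\rho-\rho_{\mathcal C}$.
\end{definition}

This is Carmona's description of the parameter introduced in \cite{V} (see \cite{SV}). Its significance is the following. For linear $G$, each irreducible representation of the maximal compact subgroup is the lowest compact type of exactly one irreducible tempered representation of $G$ with real infinitesimal character. If the highest weight is $\mu$, that infinitesimal character is $\lambda_a(\mu)$.

\begin{theorem}\label{thm:vogan}
For every $\mu\in P^+$,
\[
 \lim_{u\to\infty}\frac{\kappa x_\mu(u)}{2\pi}=\mu+\rho,\qquad
 \lim_{u\to0}\frac{\kappa x_\mu(u)}{2\pi}=\lambda_a(\mu).
\]
If $\mu$ is the highest weight of the lowest compact type of a discrete series representation $\pi$, then $a_u(x_\mu(u))\to C\deg(\pi)^{-2}$ as $u\to0$, with $C$ independent of $\pi$.
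\end{theorem}

\begin{proof}
The point $x_\mu(u)$ minimizes $Y_u-2\pi(\mu+\rho)$. These functions are uniformly strongly convex, and they converge locally uniformly as $u\to\infty$ and as $u\to0$. So their minimizers converge to the minimizers of the limits. For $u\to\infty$ this gives the first assertion.

For $u\to0$, put $y=\kappa x/2\pi$. After division by $4\pi^2$ the limit function is
\[
 F(y)=\frac12|y|^2-\langle\mu+\rho,y\rangle+\frac14\sum_{\beta\in\Pi}|\langle\beta,y\rangle| .
\]
Its minimizer lies in the closed dominant chamber $\mathcal C_\fh$ of $\Delta$, being a limit of dominant points. On $\mathcal C_\fh$ we have $\langle\rho,y\rangle=\frac14\sum_{\alpha\in\Delta}|\langle\alpha,y\rangle|$. So $F$ agrees there with
\[
 \tilde F(y)=\frac12|y|^2-\langle\mu+2\rho,y\rangle+\frac14\sum_{\gamma\in\Delta\cup\Pi}|\langle\gamma,y\rangle| .
\]

The first and last terms of $\tilde F$ are invariant under the Weyl group of $\Delta\cup\Pi$. On each orbit of this group the middle term attains its minimum in $\mathcal C$. Hence the minimizer of $\tilde F$ lies in $\mathcal C$. Since $\mu+2\rho$ is strictly dominant for $\Delta$, we have $\mathcal C\subset\mathcal C_\fh$, so $F$ and $\tilde F$ have the same minimizer. On $\mathcal C$,
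\[
 \tilde F(y)=\frac12\bigl|y-(\mu+2\rho-\rho_{\mathcal C})\bigr|^2+\text{constant},
\]
and the minimizer is $\lambda_a(\mu)$.

For a discrete series representation, $\Pi$ contains no zero weight, and $\lambda_a(\mu)$ is the Harish-Chandra parameter, which is regular. So \eqref{eq:a} converges to
\[
 \det\kappa\prod_{\gamma\in\Delta\cup\Pi}\bigl|2\pi\langle\gamma,\lambda_a(\mu)\rangle\bigr|^{-1}.
\]
By Harish-Chandra's formula, $\deg(\pi)$ is a constant multiple of the product of the numbers $|\langle\gamma,\lambda_a(\mu)\rangle|$ over the positive roots.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The distribution of the topological invariants}

Let $G$ be semisimple and fix $u>0$.

\begin{corollary}\label{cor:largest}
The function $d\mapsto Z_d(u)$ is positive definite on $\pi_1G$, and $Z_d(u)<Z_0(u)$ for $d\neq0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:witten} it is the Fourier transform of the function
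\[
 B_g(\vartheta)=|Z|\sum_{\mu\in P^+\cap(\vartheta+\Lambda^*)}a_u(x_\mu)^{g-1}
\]
on the dual group $P/\Lambda^*$. This function is strictly positive, and it is continuous by \eqref{eq:bound2}.
\end{proof}

Now let $G$ be simple and of Hermitian type. The Toledo invariant is a homomorphism $\tau\colon\pi_1G\to\R$, which we regard as a $W$-invariant element of $\fa^*$. The Milnor--Wood inequality leaves finitely many non-empty spaces $\cM(d)$, and allows values of $\tau$ of order $g$. We normalize $e^{-uf}\omega^n$ to be a probability measure on their union.

\begin{corollary}\label{cor:toledo}
As $g\to\infty$, the law of $\tau/\sqrt g$ converges to an average of finitely many centred, possibly degenerate, Gaussian laws.
\end{corollary}

\begin{proof}
By Fourier inversion, the expectation of $e^{2\pi is\tau}$ is $B_g(s\tau)/B_g(0)$. For $\mu\in P^+\cap\Lambda^*$ put $b_\mu(s)=a_u(x_{\mu+s\tau})$. These functions are positive, analytic and independent of $g$. By \eqref{eq:bound2} their sum converges locally uniformly in $s$. Let $b$ be the largest of the numbers $b_\mu(0)$, and let $J$ be the finite set where it is attained.

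Since $B_g(s\tau)\leq B_g(0)$ for all $g$, we have $b_\mu(s)\leq b$ for all $\mu$ and $s$. So for $\mu\in J$,
\[
 b_\mu(s)=b\bigl(1-2\pi^2v_\mu s^2+O(s^3)\bigr),\qquad v_\mu\geq0 .
\]
For $s$ near zero the terms with $\mu\notin J$ are, in total, exponentially smaller than $b^{g-1}$. Therefore
\[
 \frac{B_g(s\tau/\sqrt g)}{B_g(0)}\longrightarrow\frac1{|J|}\sum_{\mu\in J}e^{-2\pi^2v_\mu s^2},
\]
and L\'evy's continuity theorem applies.
\end{proof}

\subsection{Moduli spaces of $\U(p,q)$-Higgs bundles}

Let $G=\U(p,q)$ with its standard representation. The topological type is the pair $(a,b)$ of degrees of the two vector bundles. The level $k$ is convex when $k>p+q$, and we require $m=k(a+b)/(p+q)$ to be an integer.

Write $e^{i\xi}=(z_1,\dots,z_p,w_1,\dots,w_q)$. For $|\sigma|=|\sigma'|=1$ the Bethe equations are
\begin{align*}
 \frac{z_i^{k+p}}{z_1\cdots z_p}\prod_{j=1}^q\frac{1-tw_j/z_i}{1-tz_i/w_j}&=(-1)^{p-1}\sigma,\\
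 \frac{w_j^{k+q}}{w_1\cdots w_q}\prod_{i=1}^p\frac{1-tz_i/w_j}{1-tw_j/z_i}&=(-1)^{q-1}\sigma' .
\end{align*}
Consider the solutions on the unit torus with distinct $z_i$ and distinct $w_j$, up to permutations of each set of variables.

\begin{corollary}
The series $\chi_t((a,b),k)$ is the Fourier coefficient of $\sigma^a\sigma'^b$ in
\[
 \sum_{\text{solutions}}(z_1\cdots z_pw_1\cdots w_q)^m\,A_t^{\,g-1}.
\]
If $\gcd(p+q,a+b)=1$ and $k$ is large and divisible, it is the graded dimension of $H^0(\cM(a,b),\cL_k)$.
\end{corollary}

\begin{proof}
This is Theorem \ref{thm:verlinde}. In the coprime case every semistable Higgs bundle is stable, and so $\HH^2(C^\bullet)=0$ by \cite[Section 3.3]{BGG}.
\end{proof}

\subsection{The case of $\SL(2,\R)$}

Here $\Lambda=\Z$, $P^+=\R$, $\kappa=2$ and $\Pi=\{\pm2\}$. The Bethe equation is
\[
 2x+4\arctan(2x/u)=2\pi\mu .
\]
Taking $x$ as the variable of integration in \eqref{eq:witten} gives
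\[
 Z_d(u)=\frac1\pi\int_{-\infty}^{\infty}
 \frac{\bigl(2(u^2+4x^2)+8u\bigr)^g\,e^{-2ixd}}{(u-2ix)^{2g-1-2d}\,(u+2ix)^{2g-1+2d}}\,dx .
\]
For $d\geq0$ we close the contour in the lower half plane. The only possible pole there is at $x=-iu/2$. It disappears when $d>g-1$, in agreement with Milnor's inequality. For $d=g-1$ it is simple, and
\[
 Z_{g-1}(u)=2^{2g}\,\frac{e^{-u(g-1)}}{(2u)^{3g-3}} .
\]
This agrees with Hitchin's description \cite{Hi} of $\cM(g-1)$ as $2^{2g}$ copies of $H^0(K^2)$, on which the circle acts with weight two and $f$ has minimum $g-1$.

\end{document}
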